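\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\N}{\mathsf{N}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\Q}{\mathsf{Q}}
\newcommand{\Res}{\operatorname{Res}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{eg}{Example}[section]
\newtheorem*{def*}{Definition}

\begin{document}

\title{Loewner Flow and the Global Classical Limit of Conformal Blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the classical limit $c \to \infty$ of Virasoro conformal blocks far from the boundary of moduli space. For any genus, any pants decomposition, and any unitary intermediate representations, the vacuum included, the block is asymptotic to the exponential of a classical action times a non-vanishing Fredholm determinant. This holds on the whole domain in which the surface can be plumbed together from the projective structures of its pairs of pants. The domain contains the Fuchsian locus, so that the uniformizing connection of every hyperbolic surface of finite area is the limit of the stress tensor of a conformal block, in every channel. For symmetric four point blocks it contains the entire interval $0<x<1$. The proof combines a Laplace principle for the Shapovalov norm, whose rate function is the Loewner energy, with a sharp inequality that comes from a monotone quantity for Loewner flow. The rational functions and null vector equations of multiple SLE$(0)$ appear as a special case.
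\end{abstract}

\maketitle
\tableofcontents

\section{Introduction \label{sec: intro}}

Alberts, Byun, Kang, and Makarov \cite{ABKM} gave an explicit description of \textbf{multiple SLE}$(0)$, the deterministic limit of multiple SLE$(\kappa)$ found by Peltola and Wang \cite{PW}. The curves form the real locus of a rational function, and their Loewner chains are driven by the logarithmic gradient of a function $Z$ of its poles and critical points. This gradient solves the \textbf{null vector equations}, whose solutions have since been classified by Chen and Wu \cite{CW}. The formula for $Z$ came from a stationary phase heuristic in conformal field theory, which predicts that certain correlation functions behave like $Z^{-c/24}$ when the central charge $c \sim -24/\kappa$ is large. That heuristic is one case of a general principle of Al.~Zamolodchikov \cite{Zam}: if $c \to \infty$ with all weights proportional to $c$, then a \textbf{conformal block} should behave like $e^{c \mc{S}/6}$, where the gradient of $\mc{S}$ is a \textbf{projective connection} with prescribed monodromy.

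A conformal block is a power series centered at a nodal curve, and the existing results on this principle stay close to that center. At the level of formal series it was established by Be\c{s}ken, Datta, and Kraus \cite{BDK} for four points, and by Gerbershagen and Hollweck \cite{GH} in general. Desiraju, Ghosal, and Prokhorov \cite{DGP} proved it analytically for the one point block on the torus, on a disc in the nome. For results on convergence at fixed $c$ see \cite{GKRV, BGKRX, LF}. The main uses of the principle, however, are \textit{global}. To recover Fuchsian uniformization from Liouville theory \cite{ZZ, HJP} one needs it at the surface whose geodesic lengths match the intermediate weights, and this surface is not a small perturbation of the nodal curve. The holographic computation of entanglement entropy \cite{Har} needs it for the vacuum block along the real interval of cross-ratios. No local statement can give this, because zeros of the block may accumulate as $c \to \infty$ and a different exponential may take over \cite{CL}.

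In this paper we show that this does not happen. We prove the classical limit, together with its exact prefactor, on a geometrically defined domain that reaches past the Fuchsian locus and, for symmetric blocks, all the way to the opposite end of moduli space. The genus, the channel, and the complex external weights are arbitrary. The intermediate representations may be any unitary ones, including the degenerate vacuum module. We treat $c \to +\infty$ only; the limit $c \to -\infty$ that is natural for SLE is discussed in the concluding remarks.

Two objects from the theory of SLE$(0)$ drive the proof. The first is the \textbf{Loewner energy}. We show that it is the rate function of a Laplace principle for the Shapovalov norm, much as it is the rate function for SLE$(\kappa)$ in \cite{PW}. No probability measure is involved, and Gelfand's formula for the spectral radius takes the place of large deviations. The second is \textbf{Loewner flow}. The Laplace principle leaves a variational problem over univalent functions, and we solve it by growing a pair of pants into its holes and finding a monotone quantity along the flow.

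The paper is organized as follows. Section \ref{sec: results} states the results. Section \ref{sec: coherent} describes Virasoro modules as spaces of functions on the class of univalent maps. Section \ref{sec: laplace} proves the Laplace principle and Section \ref{sec: flow} solves the variational problem. In Section \ref{sec: limit} we remove the subexponential error and deduce the limit theorem and its corollaries. Section \ref{sec: examples} contains two examples, and Section \ref{sec: conclusion} explains what remains open.

\section{Formulation of Main Results \label{sec: results}}

We first recall the definition of conformal blocks, and then state the limit theorem and its consequences. The last subsection contains the two results on the Loewner energy from which the rest is derived.

\subsection{Review: Conformal Blocks}
Let $L_n$ be the generators of the Virasoro algebra with central charge $c$. For a vector field $\xi = \sum \xi_n w^{n+1}$ put $T(\xi) = \sum \xi_n L_n$, so that
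\begin{equation}\label{eq: vir}
[T(\xi), T(\eta)] = T(\xi' \eta - \xi \eta') + \frac{c}{12} \Res \xi''' \eta .
\end{equation}
We write $v$ for the highest weight vector of a module of weight $\Delta$, and $\N = L_0 - \Delta$ for the \textbf{level}. For $c \geq 1$ and $\Delta \geq 0$ the irreducible module $V(c, \Delta)$ is unitary. When $c > 1$ it is the Verma module if $\Delta > 0$, and the \textbf{vacuum module}, the quotient of the Verma module by $L_{-1} v$, if $\Delta = 0$ \cite{KR}. Its level $N$ has dimension $e^{O(\sqrt{N})}$. A projective connection is a function $\sigma$ in each chart that transforms like $\frac12 \{ D, z \}$, half the Schwarzian derivative of a fixed function $D$.

Let $Y$ be a sphere with three marked points and local coordinates $w_a$ centered at them. There is a unique functional $\rho = \rho_Y$ on the tensor product of three Verma modules with $\rho(v \otimes v \otimes v) = 1$ that satisfies the \textbf{Ward identities} \cite{FF}
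\begin{equation}\label{eq: ward}
\rho \circ \sum_a \Big( T_a(\xi) - \frac{c}{6} \Res_a \xi \sigma \Big) = 0 .
\end{equation}
Here $\xi$ is any rational vector field and $\sigma$ any projective connection with poles only at the marked points, both expressed in $w_a$. The choice of $\sigma$ is immaterial by the residue theorem. The values of $\rho$ are polynomials in $c$ and the three weights.

Now fix a connected trivalent graph $\Gamma$ with legs and at least one edge, and place such a sphere at each vertex. Marked points that belong to edges are called \textbf{holes}, and those that belong to legs are called \textbf{punctures}. Each edge and each leg carries a fixed \textbf{exponent} $\lambda$ and the weight
\[
\Delta = \frac{c}{24} (1 - \lambda^2).
\]
On legs $\lambda \in \C$ is arbitrary. On edges we assume throughout that $\lambda^2 \in (-\infty, 1]$, which is the condition for unitarity. If a hole has $\lambda^2 = 1$ we require the other two marked points of its sphere to have equal weights. Then $\rho$ vanishes on the submodule generated by $L_{-1} v$, by uniqueness, and so descends to the vacuum module.

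\begin{def*}
Let $(e_{N,i})_i$ be a real orthonormal basis of level $N$ in $V(c, \Delta_e)$. The conformal block is the power series
\begin{equation}\label{eq: block}
\mc{F}(q) = \Big( \bigotimes_Y \rho_Y \Big) \Big( \bigotimes_e \sum_{N,i} q_e^N \, e_{N,i} \otimes e_{N,i} \Big),
\end{equation}
where the two factors for an edge $e$ are inserted at its two holes $a, a'$, and $v$ is inserted at every puncture.
\end{def*}

Call radii $r = (r_a)$, one for each hole, \textbf{admissible} if every $w_a^{-1}$ extends univalently to a neighborhood of $\{ |w| \leq r_a \}$, and the resulting closed discs in each sphere are disjoint and avoid the punctures. The \textbf{plumbing domain} is
\[
\mc{Q} = \{ q : \text{there are admissible radii with } |q_e| < r_a r_{a'} \text{ for every edge } e \}.
\]
For $q \in \mc{Q}$ the identifications $w_a w_{a'} = q_e$ produce a punctured surface $X_q$. Let $\langle L_n \rangle_a$ denote the sum \eqref{eq: block} with $L_n$ inserted at the hole $a$. Where the sums converge and $\mc{F} \neq 0$, the series $\frac{6}{c \mc{F}} \sum_n \langle L_n \rangle_a w_a^{-n-2}$ are the expansions of a single projective connection $\tau_q$ on $X_q$ (see Section \ref{sec: limit}). We call it the \textbf{stress tensor} of the block.

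\subsection{The Classical Limit}
Each sphere $Y$ carries a unique projective connection $\sigma_Y$ whose only singularities are poles of order at most two at the marked points, with leading coefficients $(1 - \lambda_a^2)/4$. It is the connection of the hypergeometric equation. At each hole there is a local coordinate in which
\[
\sigma_Y = \frac{1 - \lambda_a^2}{4 w_a^2} .
\]
We call it a \textbf{normal coordinate}. It is unique up to scaling, except at a vacuum hole, where any projective chart will do. In normal coordinates the $\sigma_Y$ glue to a projective connection $\sigma_q$ on $X_q$, whose monodromy around the neck $e$ has trace $-2 \cos \pi \lambda_e$. For hyperbolic exponents these are the grafted structures of \cite{McM}, and the same coordinates are used in \cite{HJ, Fir}.

The prefactor involves two symmetric matrices indexed by pairs $(a,n)$, with $a$ a hole and $n \geq 1$, or $n \geq 2$ at a vacuum hole. Let $\nu_{a,n}^2 = \| L_{-n} v \|^2 = \frac{c}{12} n (n^2 - \lambda_a^2)$. For holes on the same sphere put
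\[
\A_{(a,l),(b,n)} = \frac{\rho_Y \big( L^a_{-l} L^b_{-n} (v \otimes v \otimes v) \big)}{\nu_{a,l} \, \nu_{b,n}},
\]
and let the other entries be zero. In normal coordinates $\A$ does not depend on $c$. The matrix $\Q$ has entry $q_e^n$ at $((a,n),(a',n))$ when $a, a'$ are the ends of $e$, and is zero elsewhere. Our main result is the following.

\begin{thm}\label{thm: main}
Use normal coordinates at all holes. On each compact subset of $\mc{Q}$ the series $\mc{F}$ converges absolutely for all large $c$, and uniformly on that subset
\begin{equation}\label{eq: main}
\lim_{c \to +\infty} \mc{F}(q) = \det (1 - \A \Q)^{-1/2}.
\end{equation}
The matrix $\A \Q$ is diagonally conjugate to a trace class operator of norm less than one, so the limit is holomorphic and has no zeros in $\mc{Q}$. Moreover $\tau_q \to \sigma_q$ for every $q \in \mc{Q}$ with all $q_e \neq 0$.
\end{thm}

No exponential appears in \eqref{eq: main} because normal coordinates absorb the classical action. It reappears in any other coordinates, by the following standard fact, which we prove for completeness. We abbreviate $q^{\Delta} = \prod_e q_e^{\Delta_e}$.

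\begin{prop}\label{prop: frames}
Suppose that $c$ is large. Near the nodal curve, two choices of local coordinates give the same stress tensor on the same surface, and their functions $q^{\Delta} \mc{F}$ differ by a factor $e^{c \gamma}$ with $\gamma$ independent of $c$.
\end{prop}

When $\Gamma$ is a tree, $X_q$ is a sphere with punctures $x_j(q)$, three of which we keep fixed, and
\[
\sigma_q = \sum_j \frac{1 - \lambda_j^2}{4 (z - x_j)^2} + \frac{C_j}{z - x_j}.
\]
The $C_j$ are the \textbf{accessory parameters}. Let $\mc{B}(x)$ be the usual block of Belavin, Polyakov, and Zamolodchikov \cite{BPZ} in the channel $\Gamma$. It is $q^{\Delta} \mc{F}$ in M\"obius local coordinates, times powers of the differences $x_j - x_k$ with exponents linear in the weights, normalized so that $\partial_j \log \mc{B} = \frac{c}{6} \Res_{x_j} \tau$.

\begin{cor}\label{cor: sphere}
On the universal cover of $\{ q \in \mc{Q} : \text{all } q_e \neq 0 \}$ there is a function $\mc{S}$ with $d \mc{S} = \sum_j C_j \, dx_j$ such that the analytic continuation of $\mc{B}$ satisfies, locally uniformly,
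\begin{equation}\label{eq: sphere}
\mc{B} = e^{c \mc{S}/6} \big( \det (1 - \A \Q)^{-1/2} + o(1) \big).
\end{equation}
\end{cor}

The strength of these statements lies in the size of $\mc{Q}$, which the next two corollaries illustrate. The first confirms a prediction of \cite{ZZ, HJP} at every point of Teichm\"uller space.

\begin{cor}\label{cor: fuchs}
Let $X$ be a complete hyperbolic surface of finite area, with a pants decomposition by geodesics of lengths $\ell_e$. Put $\lambda_e = i \ell_e / 2 \pi$, and $\lambda = 0$ at the cusps. Then $X = X_q$ for some $q \in \mc{Q}$, and $\tau_q$ converges to the Fuchsian projective connection of $X$. In genus zero the accessory parameters of the uniformization are the limits of $\frac{6}{c} \partial_j \log \mc{B}$.
\end{cor}

\begin{cor}\label{cor: four}
Let $\mc{B}(x)$ be the four point block with real weights $\Delta_1, \Delta_2, \Delta_2, \Delta_1$ at $0, x, 1, \infty$ and intermediate weight $\Delta \geq 0$, where $\Delta_1 = \Delta_2$ if $\Delta = 0$. Then \eqref{eq: sphere} holds locally uniformly on the whole interval $0 < x < 1$.
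\end{cor}

The case $\Delta = 0$ is the statement used in \cite{Har}. Vacuum channels also lead back to multiple SLE$(0)$.

\begin{cor}\label{cor: rational}
Let $\Gamma$ be a tree with $2n$ legs of exponent $\lambda = 2$, attached in pairs to $n$ vertices, and let every edge carry the vacuum module. Then $\sigma_q = \frac12 \{ R, z \}$ for a rational function $R$ of degree $n+1$ with critical points $x_j$, and $U_j = - \lim \frac{24}{c} \partial_j \log \mc{B}$ equals $-4 C_j$. These numbers solve the null vector equations
\[
\frac12 U_j^2 + \sum_{k \neq j} \frac{2 U_k}{x_k - x_j} - \sum_{k \neq j} \frac{6}{(x_k - x_j)^2} = 0 .
\]
\end{cor}

\subsection{Loewner Energy and Loewner Flow}
The formal series
\[
g(w) = w + \sum_{n \geq 1} g_n w^{1-n}
\]
form a group under composition, with Lie algebra spanned by the $L_{-n}$. It acts on formal sums of vectors of increasing level by operators $U_g$, determined by $U_{\mathrm{id}} = 1$ and
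\begin{equation}\label{eq: Ug}
\dot{U}_g = - T(\dot{g}/g') \, U_g
\end{equation}
along any path. We call $\chi_g = U_g v$ a \textbf{coherent state}. Let $\Sigma$ be the compact class of those $g$ that are univalent and zero-free on $|w| > 1$. We call $g \in \Sigma$ \textbf{analytic} if it keeps these properties on $|w| > s$ for some $s < 1$.

Consider one sphere, with $m \in \{1,2,3\}$ holes. From now on $g = (g^a)$ is an $m$-tuple and $\chi_g = \bigotimes_a \chi_{g^a}$. Let $\mc{O}$ be the ring of polynomials in the $g^a_n$, graded by the level $n$, with $g^a_1$ omitted at vacuum holes. For $c > 1$, pairing with $\chi_g$ identifies the Hilbert space completion of $\bigotimes_a V(c, \Delta_a)$ with a space $H_c$ of formal functions of $g$, in which $\mc{O}$ is dense. We write $\| \cdot \|_c$ for its norm. We will see that
\[
\| \chi_g \|^2 = e^{c \mc{K}(g)}
\]
with $\mc{K}(g) \in [0, \infty]$ independent of $c$. It is known \cite{KY, TT, Wang} that each hole contributes
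\[
\frac{1}{24} I^L + \frac{1 - \lambda^2}{12} \log \frac{1}{\operatorname{crad}}
\]
to $\mc{K}$, where $I^L$ is the Loewner energy of the curve $g^a(\partial \D)$ and $\operatorname{crad}$ is the conformal radius of its interior at $0$. This explains our terminology, but the proofs do not use it.

\begin{thm}\label{thm: laplace}
Let $S = \sum_{N \geq 1} S_N$, where $S_N \in \mc{O}$ has level $N$ and $\sup_{\Sigma^m} |S_N| \leq C \theta^N$ for some $\theta < 1$. Then $e^{cS} \in H_c$ for all large $c$, and
\[
\lim_{c \to \infty} \frac{1}{c} \log \| e^{cS} \|_c = \sup_{g \in \Sigma^m} \Big( \Re S(g) - \frac12 \mc{K}(g) \Big).
\]
The supremum may be restricted to analytic $g$.
\end{thm}

A finite-dimensional relative of this statement is due to Franks and Walter \cite{FW}. We apply it to the three point functional. For admissible radii let $\Psi_r = \rho \circ \bigotimes_a r_a^{\N}$, with $v$ inserted at the punctures. This is the functional for the coordinates $w_a / r_a$. Lemma \ref{lem: S} will show that $\Psi_r(\chi_g) = e^{c S_r(g)}$ with $S_r$ as in Theorem \ref{thm: laplace}.

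\begin{thm}\label{thm: inequality}
In normal coordinates, $2 \Re S_r(g) \leq \mc{K}(g)$ for all admissible $r$ and all analytic $g \in \Sigma^m$.
\end{thm}

Equality holds at the identity. Hence $\| \Psi_r \| = e^{o(c)}$ for every admissible $r$, and no competing saddle point can dominate.

\section{Coherent States and Grunsky Coefficients \label{sec: coherent}}

In this section $\| \cdot \|_{c, \Delta}$ is the norm on formal functions of a single series $g$ that comes from $V(c, \Delta)$. If a unitary module contains a highest weight unit vector $v$ with parameters $(c, \Delta)$, then the function $g \mapsto \langle u, U_g v \rangle$ has norm at most $\| u \|$. Apply this to $v \otimes v$, whose coherent states are $\chi_g \otimes \chi_g$. We obtain
\begin{equation}\label{eq: product}
\| F F' \|_{c + c', \Delta + \Delta'} \leq \| F \|_{c, \Delta} \, \| F' \|_{c', \Delta'} .
\end{equation}
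Taking $F' = 1$ shows that norms decrease when $c$ increases by at least one and $\Delta$ does not decrease. The same tensor product shows that $\log \langle \chi_{g'}, \chi_g \rangle$ is additive in $(c, \Delta)$. It is therefore proportional to $c$ when $\lambda$ is fixed, both as a formal series and, for $g' = g$, as a number in $[0, \infty]$. This defines $\mc{K}$. All of this holds equally for several holes.

From $\| L_{-n} u \|^2 = \| L_n u \|^2 + \langle u, [L_n, L_{-n}] u \rangle$ and induction on the level,
\begin{equation}\label{eq: energy}
\| L_{\pm n} u \| \leq C \sqrt{c} \, (N + n)^{3/2} \| u \|, \qquad n \geq 1,
\end{equation}
for $u$ of level $N$, with $C$ depending only on $\lambda$. Thus $T(\xi)$ is defined on the domain of $\N^2$, and depends continuously on $\xi$, for $\xi$ holomorphic near the unit circle.

Integrating \eqref{eq: vir} along \eqref{eq: Ug} gives the usual transformation law
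\begin{equation}\label{eq: transform}
T(g^* \eta) \, U_g = U_g \, T(\eta) + \frac{c}{12} \Res \big( g^* \eta \, \{ g, w \} \big) U_g , \qquad g^* \eta = \frac{\eta \circ g}{g'} .
\end{equation}
We also have $s^{\N} \chi_g = \chi_{g^s}$, where $g^s(w) = s g(w/s)$.

Define the \textbf{Grunsky coefficients} and logarithmic coefficients of $g$ by
\[
\log \frac{g(z) - g(w)}{z - w} = - \sum_{l,n \geq 1} b_{ln} z^{-l} w^{-n}, \qquad \log \frac{g(w)}{w} = - \sum_{n \geq 1} \beta_n w^{-n} .
\]
They are polynomials in the $g_n$. The $b_{ln}$ do not involve $g_1$, and $b_{1n} = g_{n+1}$. For $g \in \Sigma$ the matrix $(\sqrt{ln} \, b_{ln})$ has norm at most one \cite{Pom}. The Fock space of a free boson, with $[\alpha_l, \alpha_n] = l \delta_{l+n,0}$ and real charge $p$, is a unitary module with $c = 1$ and $\Delta = p^2/2$. Its coherent states are Gaussian \cite{KY, LPP}:
\begin{equation}\label{eq: gauss}
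\chi_g = \exp \Big( - \frac12 \sum_{l,n} b_{ln} \alpha_{-l} \alpha_{-n} + p \sum_n \beta_n \alpha_{-n} \Big) v .
\end{equation}
A Gaussian vector has finite norm if its quadratic part is Hilbert-Schmidt of norm less than one and its linear part is square summable \cite{Ber}. Hence for analytic $g$ the vector $s^{\N} \chi_g$ has finite norm for some $s > 1$.

\begin{lem}\label{lem: grunsky}
The following are true.
\begin{enumerate}[(i)]
\item $\| b_{l n_1} b_{l n_2} \cdots b_{l n_d} \|_{2,0} \leq 1$ for all $l$ and $n_1, \ldots, n_d$.
\item $\| \beta_n \|_{1, \Delta} \leq (2 \Delta n)^{-1/2}$ for $\Delta > 0$.
\item If a formal $g$ has $\mc{K}(g) < \infty$ then $g \in \Sigma^m$, after a translation at the vacuum holes.
\end{enumerate}
\end{lem}

\begin{proof}
Take two bosons of charge zero and put $\alpha^{\pm} = (\alpha^1 \pm i \alpha^2)/\sqrt2$. Then $\chi_g = \exp ( - \sum b_{ln} \alpha^+_{-l} \alpha^-_{-n} ) v$. Let $\mu_n$ count the occurrences of $n$ among the $n_i$. The component of $\chi_g$ along the unit vector proportional to $(\alpha^+_{-l})^d \prod_n (\alpha^-_{-n})^{\mu_n} v$ is
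\[
\pm \Big( \frac{d!}{\prod_n \mu_n!} \Big)^{1/2} \prod_n \big( \sqrt{ln} \, b_{ln} \big)^{\mu_n} .
\]
The numerical factor is at least one, which proves (i). For (ii), the component of \eqref{eq: gauss} along $\alpha_{-n} v / \sqrt{n}$ is $p \sqrt{n} \beta_n$. For (iii), parts (i) and (ii) and the Cauchy-Schwarz inequality show that the $b_{ln}$ are bounded, and so are the $\beta_n$ if $\Delta > 0$. Thus $g$ and both logarithms converge outside the unit disc.
\end{proof}

\begin{lem}\label{lem: S}
For any local coordinates and admissible radii, $\Psi_r(\chi_g) = e^{c S_r(g)}$, where $S_r$ is independent of $c$ and satisfies the hypothesis of Theorem \ref{thm: laplace}.
\end{lem}

\begin{proof}
For the moment let $c$ and the three weights be independent. The product of two three point functionals, restricted to the modules generated by $v \otimes v$, satisfies \eqref{eq: ward} with the parameters added. So the formal series $\log \Psi_r(\chi_g)$ is additive in $(c, \Delta_1, \Delta_2, \Delta_3)$. Its coefficients are polynomials, so it is linear. The vectors $(1, p_1^2/2, p_2^2/2, p_3^2/2)$ with $p_a$ real and $\sum p_a = 0$ span $\C^4$, and it is enough to prove the bound for these.

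For such parameters $\Psi_r$ is the three point functional of a free boson, which is Gaussian \cite{LPP}. Its quadratic part is the Grunsky matrix of the non-overlapping maps $w \mapsto w_a^{-1}(r_a w)$ and has norm at most one \cite{RSS}. Its linear part has bounded coefficients. Since slightly larger radii are still admissible, there is $\delta > 0$ such that for $|s| \leq 1 + \delta$ and $g \in \Sigma^m$ the number $\Psi_r(s^{\N} \chi_g)$ is the inner product of two Gaussian vectors whose quadratic parts $A, B$ have bounded Hilbert-Schmidt norms and operator norms bounded away from one. Their linear parts are bounded as well, because the $\beta_n$ grow subexponentially on the compact class $\Sigma$. The logarithm of this inner product is $-\frac12 \log \det (1 - AB)$ plus a quadratic form in the linear parts built from $A$, $B$, and $(1 - AB)^{-1}$ \cite{Ber}. It is therefore bounded and holomorphic in $s$, and Cauchy's estimate finishes the proof.
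\end{proof}

\section{The Laplace Principle \label{sec: laplace}}

We first compare the Shapovalov norm with the supremum over univalent functions. This is what makes $\| e^{cS} \|_c$ finite.

\begin{prop}\label{prop: BM}
Let $\epsilon > 0$. For every sufficiently large $c_0$ there is a constant $C$ such that every $F \in \mc{O}$ of level $N$ satisfies
\[
\| F \|_{c_0} \leq C e^{\epsilon N} \sup_{\Sigma^m} |F| .
\]
\end{prop}

\begin{proof}
Expanding in an orthonormal basis one hole at a time costs a factor $e^{O(\sqrt{N})}$, so we may take $m = 1$. We prove the bound with $3\epsilon$ in place of $\epsilon$, assuming that $|F| \leq 1$ on $\Sigma$.

First suppose that $F$ does not involve $g_1$. Let $\Sigma_0$ be the compact class of univalent $g$ with $g_1 = 0$, so that $|F| \leq 1$ on $\Sigma_0$. There are $J$ and a bounded open neighborhood $W$ of the projection of $\Sigma_0$ to the coordinates $(g_2, \ldots, g_J)$ with the following property: if
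\begin{equation}\label{eq: fat}
(g_2, \ldots, g_J) \in W \quad \text{and} \quad |g_n| \leq e^{\epsilon n} \text{ for } n > J,
\end{equation}
then $g$ is univalent on $|w| > e^{2 \epsilon}$. Indeed, otherwise a sequence of counterexamples would converge to an element of $\Sigma_0$, locally uniformly on $|w| > e^{\epsilon}$, and their difference quotients would converge uniformly on $|z|, |w| \geq e^{2\epsilon}$ to a function without zeros. By homogeneity $|F| \leq e^{2 \epsilon N}$ on the set \eqref{eq: fat}. Write $F = \sum_{\mu} F_{\mu}(g_2, \ldots, g_J) \, g^{\mu}$, where $g^{\mu}$ runs over the monomials in $g_{J+1}, g_{J+2}, \ldots$ and has level $N_\mu$. Cauchy's estimate gives $|F_{\mu}| \leq e^{2 \epsilon N - \epsilon N_\mu}$ on $W$.

For $K \geq 1$, define a norm on $\C[g_2, g_3, \ldots]$ as the infimum of the sum of the absolute values of the coefficients, over all ways of writing an element as a polynomial in the $b_{ln}$ with $l \leq K$. It is submultiplicative, and it dominates $\| \cdot \|_{2K, 0}$ by Lemma \ref{lem: grunsky} (i) and \eqref{eq: product}. Let $\mc{A}_K$ be the completion. Its characters are the formal $g$ with $|b_{ln}(g)| \leq 1$ for $l \leq K$. These compact sets decrease to $\Sigma_0$, so we can fix $K$ such that the joint spectrum of $g_2, \ldots, g_J$ in $\mc{A}_K$ lies in $W$. The holomorphic functional calculus \cite[Ch.~I, \S 4]{Bou} then gives $\| P \|_{\mc{A}_K} \leq C \sup_W |P|$ for all polynomials $P$ in these variables. Since $\| g^{\mu} \|_{\mc{A}_K} \leq 1$ and $\sum_{\mu} e^{-\epsilon N_\mu} < \infty$, we conclude that
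\[
\| F \|_{2K, 0} \leq C e^{2 \epsilon N}.
\]

Now let $\Delta > 0$ and let $F$ be general. Write $g = g^{\circ} - z$ with $g^{\circ}_1 = 0$, and expand $F$ in the Faber polynomials $\Phi_n$ of $g^{\circ}$:
\[
F(g^{\circ} - z) = \sum_{n=0}^N P_n(g^{\circ}) \, \Phi_n(z), \qquad \Phi_0 = 1, \quad \Phi_n(z) = n \beta_n(g).
\]
Here $P_n$ is the coefficient of $w^n$ in $F(g^{\circ} - g^{\circ}(w))$, a polynomial of level $N - n$. For $g^{\circ} \in \Sigma_0$ we have $|F(g^{\circ} - z)| \leq 1$ at every point $z$ omitted by $g^{\circ}$. Computing the coefficient on circles $|w| \downarrow 1$ shows that $|P_n| \leq 1$ on $\Sigma_0$. The first case, Lemma \ref{lem: grunsky} (ii), and \eqref{eq: product} now give $\| F \|_{2K+1, \Delta} \leq C (N+1)^{3/2} e^{2 \epsilon N}$. In both cases any $c_0 \geq 2K + 2$ works.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: laplace}]
Fix $\theta_1 \in (\theta, 1)$. For each $s$ the level $N$ part of $e^{sS}$ is $O(\theta_1^N)$ on $\Sigma^m$, locally uniformly in $s$. By Proposition \ref{prop: BM} there is $c_0 > 1$ such that $e^{sS} \in H_{c_0}$ for all $s$, with locally bounded norm. In particular $e^{cS} \in H_c$ for $c \geq c_0 + 1$. The lower bound for the limit follows from $|e^{cS(g)}| \leq \| e^{cS} \|_c \, \| \chi_g \|$.

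For the upper bound consider the $\ell^1$ direct sum
\[
\mc{H} = \C \oplus H_{c_0} \oplus H_{2 c_0} \oplus H_{3 c_0} \oplus \cdots .
\]
By \eqref{eq: product} it is a commutative graded Banach algebra. Let $\omega$ be a character, and let $\mathbf{e}$ be the constant function $1$ regarded as an element of $H_{c_0}$. For $F, F' \in \mc{O} \subset H_{c_0}$ we have $F \cdot F' = (FF') \cdot \mathbf{e}$ in $H_{2c_0}$, and so
\[
\omega(F) \, \omega(F') = \omega(FF') \, \omega(\mathbf{e}).
\]
If $\omega(\mathbf{e}) = 0$ then $\omega$ vanishes on $\mc{O}$, and hence on $H_{c_0}$. Otherwise $\omega / \omega(\mathbf{e})$ is a ring homomorphism on $\mc{O}$, that is, evaluation at a formal $g$. Characters have norm one, so $|\omega(\mathbf{e})| \, \| \chi_g \| \leq 1$, and $g \in \Sigma^m$ by Lemma \ref{lem: grunsky} (iii). Gelfand's formula for the spectral radius of $f = e^{c_0 S} \in H_{c_0}$ now gives
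\[
\lim_{k \to \infty} \| f^k \|_{k c_0}^{1/k} = \max_{\omega} |\omega(f)| \leq \sup_{g \in \Sigma^m} e^{c_0 ( \Re S(g) - \mc{K}(g)/2 )} .
\]
For general $c$ write $c = k c_0 + c'$ with $c_0 + 1 \leq c' < 2 c_0 + 1$, and use $\| e^{cS} \|_c \leq \| f^k \|_{k c_0} \| e^{c' S} \|_{c_0}$.

Finally, $g^s$ is analytic for $s < 1$, with $\mc{K}(g^s) \leq \mc{K}(g)$ and $S(g^s) \to S(g)$ as $s \uparrow 1$. So the supremum may be restricted to analytic $g$.
\end{proof}

\section{Loewner Flow on a Pair of Pants \label{sec: flow}}

In this section we fix one sphere $Y$ with $m$ holes and normal coordinates. Let $Y_r$ be the complement of the discs $|w_a| < r_a$.

\subsection{The Moduli of Pants}
Let $\mc{M}$ be the moduli space of genus zero surfaces with $m$ labeled boundary circles and $3 - m$ labeled punctures. The lengths of the boundary geodesics identify it with $\R_+^m$. Its cotangent vectors are the \textbf{real quadratic differentials}: those that are real along the boundary and holomorphic apart from simple poles at the punctures.

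\begin{lem}\label{lem: zeros}
A non-zero real quadratic differential has no zeros on at least one boundary circle.
\end{lem}

\begin{proof}
The double of the surface has genus $m - 1$ and $2(3-m)$ punctures, so the differential has at most $4(m-1) - 4 + 2(3-m) = 2m - 2$ zeros there. On each of the $m$ circles it is a real periodic analytic function, and so has an even number of zeros counted with multiplicity.
\end{proof}

\begin{prop}\label{prop: moduli}
The map $r \mapsto Y_r$ is a diffeomorphism from the set of admissible radii onto $\mc{M}$.
\end{prop}

\begin{proof}
The derivative of the map in $\log r_a$, paired with a real quadratic differential $\phi$, is a fixed non-zero multiple of the mean of $w_a^2 \phi$ over the circle $|w_a| = r_a$. By Lemma \ref{lem: zeros} these means cannot all vanish, so the map is a local diffeomorphism. The admissible radii form a connected set and $\mc{M}$ is simply connected, so it remains to prove properness.

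Let $Y_{r^i}$ converge in $\mc{M}$. The radii are bounded above by Koebe's theorem. They are bounded below because a small $r_a$ produces an essential annulus of large modulus. It is enough to find $\delta > 0$ such that $(1 + \delta) r^i$ is admissible along a subsequence.

Since $\lambda_a^2$ is real, $\sigma_Y$ extends by reflection to the double of $Y_{r^i}$. The doubles converge. We can therefore choose disjoint symmetric collars around the boundary circles, free of punctures, with coordinates $x \in \C / 2 \pi \mathbb{Z}$, $|\Im x| < \epsilon$. We can also choose a convergent sequence of symmetric projective connections with the same double poles as $\sigma_Y$. Subtracting these from $\sigma_Y$ leaves real quadratic differentials $\phi_i$.

On each collar $\sigma_Y$ is the potential of a Hill equation $\psi'' + u_i \psi = 0$. In the coordinate $\arg w_a$ this equation is $\psi'' + \lambda_a^2 \psi / 4 = 0$. So its monodromy has trace $2 \cos \pi \lambda_a$, and a non-zero real solution has at most one zero in a half-open period. If the $\phi_i$ were unbounded, a subsequence of $\phi_i / \| \phi_i \|$ would have a non-zero limit. By Lemma \ref{lem: zeros}, on some circle $u_i$ would then tend uniformly to $+\infty$ or to $-\infty$. By Sturm comparison the first case contradicts the bound on zeros, and the second contradicts the value of the trace. We may thus assume that the $u_i$ converge.

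Suppose that $\lambda_a^2 < 1$. Let $\psi_{\pm}$ be the solutions corresponding to $e^{\pm i \lambda_a \arg w_a / 2}$, scaled so that $|\psi_\pm(0)| + |\psi_\pm'(0)| = 1$, and pass to a convergent subsequence. The limits have no real zeros. Indeed, if $\lambda_a^2 \leq 0$ they are non-zero limits of positive solutions. If $\lambda_a^2 > 0$ they have a non-real Floquet multiplier, and so are independent of their conjugates. Now $\log w_a$ is the multiple of $\int dx / (\psi_+ \psi_-)$ with period $2 \pi i$. Therefore $w_a$ extends univalently to a collar of fixed width, as required.

If $\lambda_a^2 = 1$, take $\psi_{\pm}$ with initial data $(1, \pm i)$. The same argument extends $\tilde{w} = \psi_+ / \psi_-$ to a collar of fixed width. After interchanging $\psi_{\pm}$ if necessary, $\tilde{w} = M_i(w_a / r_a^i)$ for an automorphism $M_i$ of $\D$. The inverses of $\tilde{w}$ are univalent on a fixed disc of radius greater than one and omit two points of $Y$, so they form a normal family. Since $r_a^i$ is bounded below, the chain rule at the marked point bounds $|M_i'(0)|$ from below. Hence the $M_i$ stay in a compact set, and $w_a$ again extends to a collar of fixed width.
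\end{proof}

\subsection{A Monotone Quantity}
The next inequality is classical, see \cite{BFP}. We write $\langle \cdot \rangle_0$ for the mean over a period.

\begin{lem}\label{lem: schwarzian}
Let $\vartheta$ be the lift to $\R$ of an orientation preserving circle diffeomorphism. For $\lambda^2 \leq 1$,
\[
\mc{E}(\vartheta) := \big\langle (\vartheta'' / \vartheta')^2 - \lambda^2 (\vartheta'^2 - 1) \big\rangle_0 \geq 0 .
\]
\end{lem}

\begin{proof}
Since $\langle \vartheta'^2 \rangle_0 \geq 1$ we may take $\lambda = 1$. Put $u = \frac12 \{ \vartheta, x \} + \frac14 \vartheta'^2$. The function $\vartheta'^{-1/2} \sin \frac12 (\vartheta - \vartheta(x_0))$ is a positive Dirichlet solution of $\psi'' + u \psi = 0$ on $(x_0, x_0 + 2 \pi)$. Hence $\int f'^2 \geq \int u f^2$ on this interval for $f = \sin \frac12 (x - x_0)$. Averaging over $x_0$ gives $\langle u \rangle_0 \leq \frac14$. This is the claim, because $\langle \{ \vartheta, x \} \rangle_0 = - \frac12 \langle (\vartheta''/\vartheta')^2 \rangle_0$.
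\end{proof}

Put $\hat{T}(\xi) = T(\xi) - \Delta \xi_0$, and express vector fields near the hole $a$ in the coordinate $w = w_a / r_a$. In normal coordinates the Ward identity reads
\begin{equation}\label{eq: ward2}
\Psi_r \circ \sum_{\text{holes } a} \hat{T}_a(\xi) = 0
\end{equation}
for rational $\xi$ that vanish at the punctures. For large $c$ the functional $\Psi_r$ is bounded, by Lemma \ref{lem: S} and Theorem \ref{thm: laplace}. By Runge's theorem and \eqref{eq: energy}, the identity \eqref{eq: ward2} then holds on the domain of $\N^2$ for every $\xi$ that is holomorphic near $Y_r$ and vanishes at the punctures.

There is a similar identity for a single analytic $g \in \Sigma$. Let $\iota$ map $\D$ conformally onto the interior of $g(\partial \D)$ with $\iota(0) = 0$, and let $h = \iota^{-1} \circ g$ be the \textbf{welding} of $g$. Every orientation preserving analytic circle diffeomorphism is a welding, and $g$ and $\iota$ depend smoothly on it. If $\eta$ is holomorphic near $\overline{\D}$ and $\eta(0) = 0$, then
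\begin{equation}\label{eq: disc}
T(h^* \eta) \chi_g = \Big( \Delta \eta'(0) + \frac{c}{12} \cdot \frac{1}{2 \pi i} \oint h^* \eta \, \{ h, w \} \, dw \Big) \chi_g .
\end{equation}
To see this, approximate $\iota_* \eta$ by polynomials that vanish at $0$ and apply \eqref{eq: transform} to $v$. Then use $\{ g, w \} = \{ h, w \} + h'^2 \{ \iota, h \}$, where the last term does not contribute to the integral. For the radial field $\eta(z) = z$ write $h^{-1}(e^{ix}) = e^{i \vartheta(x)}$. Changing variables to $z = e^{ix}$ and using
\[
z^2 \{ h^{-1}, z \} = \tfrac12 - \tfrac12 \vartheta'^2 - \{ \vartheta, x \}, \qquad (h/h')_0 = \langle \vartheta'^2 \rangle_0,
\]
we find that
\begin{equation}\label{eq: eigen}
\hat{T}(h/h') \, \chi_g = - \frac{c}{24} \, \mc{E}(\vartheta) \, \chi_g .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm: inequality}]
Let $h_a$ be the welding of $g^a$. Glue a unit disc, with coordinate $z_a$, into each hole of $Y_r$ by $z_a = h_a(w_a / r_a)$. For $s \geq 0$ let $Y'_s$ be the complement of the discs $|z_a| < e^{-s}$ in the resulting sphere. This is a Loewner-Kufarev flow that grows the pants into its holes. By Proposition \ref{prop: moduli} there are unique admissible radii $r(s)$ and conformal maps $\varphi_s : Y_{r(s)} \to Y'_s$ that respect the labels. They depend smoothly on $s$, and the maps extend across the boundary by reflection. Define new weldings by
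\[
h_{a,s}(w) = e^{s} \, z_a \circ \varphi_s \circ w_a^{-1} (r_a(s) w),
\]
and let $g_s$ be the corresponding analytic element of $\Sigma^m$, so that $g_0 = g$. We follow the quantity
\[
G(s) = \Psi_{r(s)}(\hat{\chi}_s), \qquad \hat{\chi}_s = \chi_{g_s} / \| \chi_{g_s} \| .
\]
Note that $\frac1c \log |G(s)| = \Re S_{r(s)}(g_s) - \frac12 \mc{K}(g_s)$ does not depend on $c$. On a bounded interval of $s$ we may therefore take $c$ so large that the $\Psi_{r(s)}$ are bounded functionals. Both $\Psi_{r(s)}$ and $\chi_{g_s}$ decay exponentially in the level, locally uniformly in $s$, which justifies differentiating.

The vector field $\xi = \dot{\varphi}_s / \varphi_s'$ is holomorphic near $Y_{r(s)}$ and vanishes at the punctures. Differentiating the definition of $h_{a,s}$ gives
\begin{equation}\label{eq: velocity}
\zeta_a := \frac{\dot{h}_a}{h_a'} = \frac{h_a}{h_a'} + \xi + \frac{\dot{r}_a}{r_a} w .
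\end{equation}
The field $\zeta_a$ is tangent to the circle, so $\hat{T}(\zeta_a)$ is skew-symmetric. Since $g^a = \iota_a \circ h_a$ we have $\dot{g}^a / (g^a)' = \zeta_a + h_a^* (\dot{\iota}_a / \iota_a')$, and the second term acts on the coherent state as a scalar by \eqref{eq: disc}. Hence \eqref{eq: Ug} gives
\[
\frac{d}{ds} \hat{\chi}_s = - \sum_a \hat{T}_a(\zeta_a) \hat{\chi}_s + i \mu \hat{\chi}_s ,
\]
where $\mu$ is real because $\hat{\chi}_s$ is a unit vector. The derivative of $\Psi_{r(s)}$ is $\Psi_{r(s)} \circ \sum_a (\dot{r}_a / r_a) \hat{T}_a(w)$. Combining these with \eqref{eq: velocity}, and then using \eqref{eq: ward2} and \eqref{eq: eigen}, we obtain
\[
\dot{G} = - \Psi_{r(s)} \Big( \sum_a \hat{T}_a \big( \xi + h_a / h_a' \big) \hat{\chi}_s \Big) + i \mu G = \Big( \frac{c}{24} \sum_a \mc{E}(\vartheta_{a,s}) + i \mu \Big) G .
\]
By Lemma \ref{lem: schwarzian}, $|G(s)|$ is non-decreasing.

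The surface $Y'_s$ contains an annulus of modulus $s / 2 \pi$ around each hole. Such an annulus separates the disc $|w_a| < r_a(s)$ from two fixed points of $Y$, so $r_a(s) \to 0$ as $s \to \infty$. By Lemma \ref{lem: S} and homogeneity, $S_{r(s)} \to 0$ uniformly on $\Sigma^m$. Since $\mc{K} \geq 0$ we conclude that
\[
\Re S_r(g) - \tfrac12 \mc{K}(g) \leq \limsup_{s \to \infty} \Re S_{r(s)}(g_s) = 0 . \qedhere
\]
\end{proof}

\section{The Classical Limit \label{sec: limit}}

\subsection{A Uniform Bound}
Theorems \ref{thm: laplace} and \ref{thm: inequality} give $\| \Psi_r \| = e^{o(c)}$, and we now improve this to $O(1)$. Let $\sqrt{c} \, y_{a,n}(g)$ be the component of $\chi_g$ along the unit vector $L^a_{-n} v / \nu_{a,n}$. By \eqref{eq: transform}, $\sqrt{c} \, \nu_{a,n} \, y_{a,n}$ is the coefficient of $w^{-n-2}$ in
\begin{equation}\label{eq: bers}
\frac{c}{12} \{ g^a, w \} + \Delta_a \Big( \frac{(g^a)'}{g^a} \Big)^2 ,
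\end{equation}
and this coefficient is $- \nu_{a,n}^2 \, g^a_n$ plus non-linear terms. So the $y_{a,n}$ are independent of $c$ and generate $\mc{O}$ freely. We write $\| y \|$ for the $\ell^2$ norm.

Along a line $g = \mathrm{id} + t \gamma$, with $\gamma$ having finitely many coefficients, $\chi_g$ is holomorphic in $t$ and $\mc{K} = \| y \|^2 + O(t^3)$. Theorem \ref{thm: inequality} therefore shows that $S_r$ has no linear term in $y$, and that its quadratic term $\frac12 y^{\mathsf{T}} \A_r y$ satisfies
\begin{equation}\label{eq: A}
\| \A_r \| \leq 1 .
\end{equation}
Expanding $\Psi_r(\chi_g)$ to second order identifies $\A_r$ with the block of $\A$ belonging to $Y$, multiplied on both sides by $\operatorname{diag}(r_a^n)$. In particular $\A$ is independent of $c$.

\begin{prop}\label{prop: uniform}
In normal coordinates and for admissible $r$, the norm $\| \Psi_r \|$ is bounded as $c \to \infty$.
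\end{prop}

\begin{proof}
Choose $\delta > 0$ such that $r' = e^{4 \delta} r$ is admissible, and put $S = S_{r'}$. Let $F_N$ be the level $N$ part of $e^{cS}$. It is enough to prove that $\| F_N \|_c \leq C e^{3 \delta N}$ for all $N$ and all large $c$.

We first claim that for some $\epsilon > 0$,
\begin{equation}\label{eq: small}
|S(y)| \leq \frac{1 + \delta}{2} \| y \|^2 \qquad \text{whenever } \| y \|^2 \leq \epsilon .
\end{equation}
By Lemma \ref{lem: S} and scaling there is $R > 1$ such that the series $S$ converges uniformly on the tuples $g$ that are univalent and zero-free on $|w| > R$. The map from $g$ to the coefficients $t_n$ of \eqref{eq: bers} is holomorphic near the identity, from the space normed by $\sum n^3 |g_n| R^{-n}$ to the space normed by $\sum |t_n| R^{-n}$, and its derivative is invertible. (At a vacuum hole we restrict to $n \geq 2$.) Small elements of the first space are univalent and zero-free on $|w| > R$, and the second norm is at most $C \| y \|$. By the inverse function theorem $S$ is bounded and holomorphic on a small $\ell^2$ ball. So $S = \frac12 y^{\mathsf{T}} \A_{r'} y + O(\| y \|^3)$, and \eqref{eq: small} follows from \eqref{eq: A}. We take $\epsilon$ so small that also $(1 - 3 \epsilon)^{-1} \leq e^{\delta}$.

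If $N \geq \epsilon c$ and $c$ is large, Theorems \ref{thm: laplace} and \ref{thm: inequality} give
\[
\| F_N \|_c \leq \| e^{cS} \|_c \leq e^{\delta \epsilon c} \leq e^{\delta N} .
\]

Now let $N < \epsilon c$. Let $y^{\mu}$ be a monomial of level $N$ and degree $d \leq N$, and put $k = \lfloor (c-1)/2 \rfloor$. In the $k$th tensor power of the module with central charge $2$, the coherent state has component $(2^d k! / \mu! (k-d)!)^{1/2} y^{\mu}$ along a unit vector. Hence for large $c$
\[
\| y^{\mu} \|_c^2 \leq \| y^{\mu} \|_{2k}^2 \leq \frac{\mu!}{((1 - 3 \epsilon) c)^d} \leq e^{\delta N} \frac{\mu!}{c^d} .
\]
On the torus $|y_i|^2 = \mu_i / c$ we have $\| y \|^2 = d / c \leq \epsilon$. By \eqref{eq: small} and Cauchy's estimate, the coefficient of $y^{\mu}$ in $e^{cS}$ is at most $e^{(1 + \delta) d / 2} \prod_i (c / \mu_i)^{\mu_i / 2}$. The corresponding term of $F_N$ therefore has norm at most
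\[
e^{\delta N} \prod_{\mu_i > 0} \Big( \frac{\mu_i! \, e^{\mu_i}}{\mu_i^{\mu_i}} \Big)^{1/2} \leq e^{\delta N} (e \sqrt{N})^{O(\sqrt{N})},
\]
because a monomial of level $N$ involves $O(\sqrt{N})$ distinct variables. There are $e^{O(\sqrt{N})}$ such monomials, and the bound follows.
\end{proof}

\subsection{Proofs of the Main Results}
We begin with remarks that hold in any local coordinates. If $|q_e| < r_a r_{a'}$ for admissible radii, then the term of \eqref{eq: block} with levels $(N_e)$ is at most
\begin{equation}\label{eq: terms}
\prod_Y \| \Psi_{Y,r} \| \prod_e e^{O(\sqrt{N_e})} \Big( \frac{|q_e|}{r_a r_{a'}} \Big)^{N_e} .
\end{equation}
So $\mc{F}$ converges for large $c$. In the same way \eqref{eq: energy} gives
\begin{equation}\label{eq: modes}
|\langle L_{-n} \rangle_a| \leq C \sqrt{c} \, n^{3/2} r_a^{-n} \prod_Y \| \Psi_{Y,r} \|, \qquad n \geq 1,
\end{equation}
and moving an operator across an edge gives $\langle L_n \rangle_a = q_e^n \langle L_{-n} \rangle_{a'}$. Thus the series that define $\tau_q$ converge on the necks and agree under plumbing. The last identity can also be written as
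\begin{equation}\label{eq: neck}
\langle T(f w_a) \rangle_a = \langle T(f w_{a'}) \rangle_{a'}
\end{equation}
for any holomorphic function $f$ on the neck. By \eqref{eq: ward}, the series for $\tau_q - \sigma_Y$ at the holes of $Y$ have zero total residue against every rational vector field that has poles only at the holes and vanishes at the punctures. By Cauchy's formula they are the expansions of one quadratic differential with at most simple poles at the punctures. So $\tau_q$ is a projective connection on $X_q$.

\begin{proof}[Proof of Theorem \ref{thm: main}]
A compact subset of $\mc{Q}$ is covered by finitely many polydiscs $|q_e| < r_a r_{a'}$. By \eqref{eq: terms} and Proposition \ref{prop: uniform} the series is dominated there, uniformly in large $c$, by a convergent one. It is therefore enough to find the limit of each coefficient.

Use the variables $z = \sqrt{c} \, y$. The formal series $\log \langle \chi_{g'}, \chi_g \rangle$ is $c$ times a series that begins with $\sum \overline{y_i'} y_i$, so it converges coefficientwise to $\sum \overline{z_i'} z_i$. At each level the inner product of $H_c$ thus converges to the Fock inner product $\langle z^{\mu}, z^{\mu'} \rangle = \mu! \, \delta_{\mu \mu'}$. Likewise $\prod_Y \rho_Y(\chi_g)$ converges coefficientwise to $\exp (\frac12 z^{\mathsf{T}} \A z)$. The coefficients of $\mc{F}$ therefore converge to those of
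\[
\exp \big( \tfrac12 \partial_z^{\mathsf{T}} \Q \partial_z \big) \exp \big( \tfrac12 z^{\mathsf{T}} \A z \big) \Big|_{z = 0} = \det (1 - \A \Q)^{-1/2}.
\]
Conjugation by $\operatorname{diag}(r_a^n)$ turns $\A \Q$ into the product of $\bigoplus_Y \A_r$ and a matrix with entries $(q_e / r_a r_{a'})^n$. By \eqref{eq: A} this product is trace class of norm less than one. This proves \eqref{eq: main} and the absence of zeros.

In particular $\mc{F}$ is bounded away from zero for large $c$. The Laurent coefficients of $\tau_q - \sigma_q$ on a neck are $\frac{6}{c \mc{F}} \langle L_n - \Delta \delta_{n0} \rangle_a$. For $n = 0$ this is $\frac{6}{c} q_e \partial_{q_e} \log \mc{F}$, and for $n \neq 0$ we use \eqref{eq: modes}. We find that $\tau_q - \sigma_q = O(c^{-1/2})$ on the necks, and hence on compact subsets of $X_q$ by the maximum principle.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: frames}]
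Rescaling a coordinate only rescales $q$, so we may assume that the two choices have the same first derivatives. Join them by a linear path $w_a^s$, and write $\partial_s w_a^s = \eta_a(w_a^s)$ with $\eta_a(w) = O(w^2)$. By \eqref{eq: vir} and the uniqueness in \eqref{eq: ward}, $\partial_s \rho = - \rho \circ \sum_a T_a(\eta_a)$. The bounds of Lemma \ref{lem: S} are uniform in $s$, so for large $c$ all blocks converge on a common polydisc.

For each $s$ the plumbing parameters are local coordinates on the deformation space of the nodal curve \cite{HK}. Hence for small $q$ there is a path $q(s)$ along which the plumbed surface is constant. A fixed point of that surface moves in $Y$ with a velocity $-\xi_Y$, where $\xi_Y$ is holomorphic and vanishes at the punctures. Differentiating $w_a w_{a'} = q_e$ gives, on each neck,
\[
\frac{\eta_a - \xi_a}{w_a} + \frac{\eta_{a'} - \xi_{a'}}{w_{a'}} = \frac{\dot{q}_e}{q_e},
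\]
where $\xi_a$ is $\xi_Y$ in the coordinate $w_a$. By \eqref{eq: neck} and then \eqref{eq: ward},
\[
q^{-\Delta} \frac{d}{ds} \big( q^{\Delta} \mc{F} \big) = \sum_e \frac{\dot{q}_e}{q_e} \langle L_0 \rangle_a - \sum_a \langle T(\eta_a) \rangle_a = - \sum_a \langle T(\xi_a) \rangle_a = - \frac{c}{6} \, \mc{F} \sum_a \frac{1}{2 \pi i} \oint \xi_a \sigma_Y \, dw_a .
\]
The last sum does not depend on $c$, which proves the statement about $q^{\Delta} \mc{F}$.

Now repeat the computation with $T(\zeta)$ inserted at the hole $a$. The only new term is $- \langle [T(\eta_a - \xi_a), T(\zeta)] \rangle_a$. By \eqref{eq: vir} this says that the series for $\tau_q$ changes exactly as a fixed projective connection does when the coordinate $w_a$ moves with velocity $\eta_a - \xi_a$. That is the velocity of $w_a$ on the fixed surface, so $\tau_q$ is independent of $s$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: sphere}]
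By Proposition \ref{prop: frames}, for small $q$ we have $\mc{B} = e^{c \mc{S}/6} \mc{F}$, with $\mc{F}$ in normal coordinates and $\mc{S}$ independent of $c$. Take the logarithmic derivative, divide by $c/6$, and let $c \to \infty$. Theorem \ref{thm: main} gives $d \mc{S} = \sum_j C_j \, dx_j$. This form is holomorphic on the connected set $\{ q \in \mc{Q} : \text{all } q_e \neq 0 \}$, so it is closed there. The identity $\mc{B} = e^{c \mc{S}/6} \mc{F}$ then provides the analytic continuation, and \eqref{eq: main} gives \eqref{eq: sphere}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: fuchs}]
Lift the geodesic $e$ to the imaginary axis of the upper half-plane, with coordinate $u$. The function $w = u^{2 \pi i / \ell_e}$ is a coordinate on a collar, the geodesic is a circle $|w| = \text{const}$, and $\frac12 \{ u, w \} = (1 - \lambda_e^2)/4w^2$. Cut $X$ along all the geodesics and cap the boundary circles with discs in the coordinates $w^{\pm 1}$. Each pair of pants becomes a sphere to which the Fuchsian connection extends with the double poles of $\sigma_Y$. It therefore equals $\sigma_Y$, and the $w^{\pm 1}$ are normal coordinates. The geodesics define admissible radii, $X = X_q$ with $|q_e| = r_a r_{a'}$, and $\sigma_q$ is the Fuchsian connection. Slightly larger radii are also admissible, so $q \in \mc{Q}$. Now apply Theorem \ref{thm: main} and Corollary \ref{cor: sphere}.
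\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: four}]
Let $Y$ have one hole and punctures of weights $\Delta_1, \Delta_2$, and let the second sphere be its mirror image. For admissible $r$ the point $q = r^2$ lies in $\mc{Q}$, and $X_q$ is the double of $Y_r$. The cross-ratio of the double identifies $\mc{M}$ with the interval $(0,1)$. By Proposition \ref{prop: moduli} the map $r \mapsto x$ is a diffeomorphism onto this interval, and Corollary \ref{cor: sphere} applies along it.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: rational}]
On each sphere $\sigma_Y$ is, in a suitable global coordinate, either zero or $\frac12 \{ z^2, z \}$. Since $\Gamma$ is a tree, the developing map $R$ of $\sigma_q$ is single-valued on $X_q = \widehat{\C}$. Its critical points are the $x_j$ and they are simple, so $R$ is rational of degree $n+1$. At a simple critical point the expansion $\frac12 \{ R, z \} = -\frac34 (z - x_j)^{-2} + C_j (z - x_j)^{-1} + E_j + \cdots$ satisfies $C_j^2 + E_j = 0$. Inserting the partial fraction expansion of $\sigma_q$ and $C_j = -U_j/4$ gives the null vector equations. The formula for $U_j$ as a limit is Corollary \ref{cor: sphere}.
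\end{proof}

\section{Examples \label{sec: examples}}

\begin{eg}
Consider four punctures of exponent $1/2$, that is, of weight $c/32$. The sphere $Y$ is the quotient of the $w$-sphere by $w \sim 1/w$, with punctures at $w = \pm 1$ and the hole at $w = 0$. The coordinate $w$ is normal for every $\lambda$, and the admissible radii are $r < 1$. Gluing two copies gives the pillow geometry of \cite{MSZ}, with $q$ the elliptic nome, and $\mc{Q}$ is the whole unit disc. The vector fields $w^{1-n} - w^{1+n}$ descend to $Y$, so $\rho \circ (L_{-n} - L_n) = 0$ and $\A$ is the identity matrix. For $\Delta > 0$ Theorem \ref{thm: main} reads
\[
\lim_{c \to \infty} \mc{F}(q) = \prod_{n \geq 1} (1 - q^{2n})^{-1/2}, \qquad |q| < 1.
\]
The limit is singular on the unit circle, so the domain in the theorem cannot be enlarged in general.
\end{eg}

\begin{eg}
Let $\Gamma$ have no legs and let every edge carry the vacuum module. Then each $\sigma_Y$ is trivial and the normal coordinates are M\"obius maps. Radii are admissible exactly when the round discs are disjoint, and $\sigma_q$ is the connection of a Schottky uniformization of $X_q$. The theorem says that the vacuum block of any genus stays bounded in the Schottky frame and converges throughout $\mc{Q}$.
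\end{eg}

\section{Concluding Remarks \label{sec: conclusion}}

Corollary \ref{cor: rational} places the formulas of \cite{ABKM} inside the general classical limit. For real configurations they show that $U_j = \partial_j \log Z$, so the exponential in \eqref{eq: sphere} is a constant multiple of $Z^{-c/24}$. The sign of $c$, however, is opposite to the one for SLE$(\kappa)$. Unitarity enters our argument at every stage, and we prove nothing about $c \to -\infty$ or about non-unitary intermediate weights. A saddle point that is exponentially small for one sign of $c$ is exponentially large for the other, so we do not expect Theorem \ref{thm: main} to carry over on the same domain.

We also make no claim outside $\mc{Q}$. For a surface that is the double of a pair of pants, Proposition \ref{prop: moduli} shows that $\mc{Q}$ contains the entire real moduli space. In complex directions there are branch points of $\mc{S}$, such as the zeros of $1 - x + x^2$ in the four point example of \cite{ABKM}, and it would be interesting to locate the zeros of the block near them. Theorem \ref{thm: laplace} holds in any local coordinates and may be useful for this.

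Finally, integrating the derivative of $\log |G|$ in the proof of Theorem \ref{thm: inequality} bounds the Loewner energy from below by a Schwarzian action accumulated along the flow. This resembles the duality of Viklund and Wang \cite{VW} between the Loewner and Loewner-Kufarev energies, now with several curves coupled through a pair of pants. It is natural to look for a version on a general bordered surface, where Lemma \ref{lem: zeros} is no longer available.

\end{document}
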